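# The Bernoulli property for stationary systems of Gaussian processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Particles start at the points of a Poisson process on $\mathbb R$ and move independently according to a Gaussian process. Kabluchko determined when such a system is stationary. We ask when it is Bernoulli, that is, when it can be coded from independent noise. Let the motion be a fractional Brownian motion of Hurst index $H$ plus an independent, band-limited, stationary Gaussian process whose spectral measure $\nu$ has positive dimension. The system always has the Kolmogorov property. We prove that it is Bernoulli if and only if $\int|\theta-\theta'|^{H-1}\nu(d\theta')<\infty$ for $\nu$-almost every $\theta$. In particular, a Poisson suspension can be Kolmogorov without being Bernoulli. We also obtain a continuum of pairwise nonisomorphic Kolmogorov systems of Gaussian particles, and a Brown–Resnick max-stable process with trivial tail that is not a factor of independent noise.

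## 1. Introduction

### 1.1. Statement of the problem

Let $\{U_i\}$ be a Poisson process on $\mathbb R$ with intensity $\mathfrak m$, and let $\xi_i$ be independent copies of a continuous Gaussian process $\{\xi(t),t\in\mathbb R\}$. The paths $V_i=U_i+\xi_i$ form a Poisson process on $C(\mathbb R)$, denoted by $GS(\mathfrak m,\xi)$. Kabluchko [7] showed that the stationary systems of this kind form three families; see [3, 14] for extensions. Two of these families contain, for every centered Gaussian process $W$ with stationary increments, the systems

$$GS(dx,W)\qquad\text{and}\qquad GS\big(e^{-x}dx,\;W-\tfrac12\operatorname{Var}W\big).\tag{1}$$

The pointwise maximum of the second system is the Brown–Resnick process [9].

We regard a stationary system as a probability preserving transformation, namely the time shift by one unit.

**Definition 1.1.** A system is *Bernoulli* if it is isomorphic to the shift on an i.i.d. sequence. It is *Kolmogorov* if the shifts of some $\sigma$-field are increasing, generate everything, and have trivial intersection.

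Bernoulli systems are Kolmogorov. The converse is false in general [15, 16], the best-known natural counterexample being random walk in random scenery [11, 5]. For a single stationary Gaussian process the two properties coincide. They also hold together in the classical Poisson systems of independent particles: the ideal gas [22], any system whose one-particle dynamics is dissipative, and systems of random walks or null recurrent countable Markov chains [10, 4]. The entropy of general Poisson suspensions is studied in [6], and ergodicity and mixing of Brown–Resnick processes in [8, 2].

We know of no earlier Poisson suspension or max-stable process that is Kolmogorov but not Bernoulli. We show that both occur in the setting (1), and we locate the transition exactly in a natural class.

### 1.2. Statement of the main results

Let $W_H$ be a fractional Brownian motion with Hurst index $H\in(0,1)$. Throughout, $Y$ is an independent centered stationary Gaussian process with covariance

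$$r(t)=\int e^{it\theta}\nu(d\theta),$$

where $\nu$ is a finite symmetric measure on $[-1,1]$. Write $B(\theta,\rho)=[\theta-\rho,\theta+\rho]$. We say that $\nu$ has *positive dimension* if

$$\liminf_{\rho\to0}\frac{\log\nu(B(\theta,\rho))}{\log\rho}>0\quad\text{for $\nu$-a.e. }\theta .$$

Define the potential $I_H(\theta)=\int|\theta-\theta'|^{H-1}\nu(d\theta')$.

**Theorem 1.1.** *Let $\mathfrak P=GS(dx,W_H+Y)$.*

1. *$\mathfrak P$ is Kolmogorov.*
2. *If $I_H<\infty$ $\nu$-a.e., and in particular if $Y=0$, then $\mathfrak P$ is Bernoulli.*
3. *If $\nu$ has positive dimension and $\nu(I_H=\infty)>0$, then $\mathfrak P$ is not Bernoulli.*

Some assumption on $\nu$ is needed in part 3. An atom at $0$ has infinite potential but does not change the law of the system.

For $0<\rho<1/2$, the law $\nu$ of $\sum_{k\ge1}\pm\rho^k$ with independent fair signs is a Cantor measure. On its support it satisfies $\nu(B(\theta,s))\asymp s^\alpha$ for $s\le1$, where $\alpha=\log2/\log(1/\rho)$. This gives an explicit example.

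**Corollary 1.1.** *Let $H=1/2$ and $r(t)=\prod_{k\ge1}\cos(\rho^kt)$. Then $\mathfrak P$ is Kolmogorov for all $\rho\in(0,1/2)$, and it is Bernoulli if and only if $\rho>1/4$.*

Bernoulli systems are classified by their entropy. The systems in part 3 retain more information about the motion.

**Theorem 1.2.** *There is a process $Y$ for which the Kolmogorov systems $GS(dx,W_H+Y)$, $0<H<1$, are pairwise nonisomorphic. In fact, if $H<H'$, the system with index $H$ is not a factor of the system with index $H'$.*

The failure of the Bernoulli property can even be visible in the maximum alone.

**Theorem 1.3.** *There is a Brown–Resnick process $\eta$ that is Kolmogorov and has trivial tail $\bigcap_t\sigma(\eta(s),s\le t)$, but for which $(\eta(t))_{t\in\mathbb Z}$ is not a factor of an i.i.d. sequence.*

### 1.3. Organization of the paper

Section 2 contains the proof of Theorem 1.1. Theorems 1.2 and 1.3 are proved in Section 3, and Section 4 lists open questions.

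## 2. Proof of the main result

### 2.1. Idea of the proof

We view $Y_i$ as a mark carried by a fractional Brownian particle, and we observe the mark when the particle visits a fixed window. The unmarked system is Bernoulli (Proposition 2.1). If the potential is finite, the covariances of a mark along the visits are square summable. The observed marks can then be built from independent noise (Proposition 2.2).

If the potential is infinite, marks can be predicted from earlier visits. A list of all marks seen during $n$ steps then has entropy $o(n)$ (Proposition 2.4). This list explains the observations, whereas an independent list does not (Proposition 2.3). Concentration of measure rules this out in a Bernoulli system (Lemma 2.3).

The last step is a form of the extremality, or blowing-up, property of Bernoulli processes; see [13]. The list of marks plays the role of the scenery in [11]. Our induction over scales follows the spirit of that paper and uses sprinkling as in [21].

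### 2.2. Notation

Let $\mu$ be the intensity on $C(\mathbb R)$ of one of the systems (1), with $W(0)=0$. It is shift invariant. The *marked system* $\Pi=\{(X_i,Y_i)\}$ is the Poisson process with intensity $\mu\otimes\operatorname{Law}(Y)$. The system $\{X_i+Y_i\}$ is a factor of $\Pi$.

Fix a window $A\subset\mathbb R$ with $\mu(x(0)\in A)<\infty$. The set of *visits* of a path $x$ is $\tau(x)=\{t\in\mathbb Z:x(t)\in A\}$. Put

$$\tau_n=\tau\cap[0,n),\qquad L(n)=\mu(\tau_n\ne\emptyset),\qquad u(t)=\mu(0,t\in\tau).$$

In the *fractional case*, $\mu$ is the intensity of $GS(dx,W_H)$ and $A=[-b,b]$, with $b=1$ unless stated otherwise. Self-similarity and the bound on the Gaussian density give

$$L(n)\le Cn^H,\qquad u(t)\le C(1+|t|)^{-H},\qquad \int|\tau_n|^2d\mu\le Cn^{2-H}.\tag{2}$$

For $t>0$, the Mandelbrot–Van Ness representation splits $X=U+W_H$ as

$$X(t)=P(t)+F(t),\qquad P(t)=U+t^HS(\log t),\qquad F(t)=c_H\int_0^t(t-s)^{H-1/2}d\beta(s).\tag{3}$$

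Here $\beta$ is the driving Brownian motion. The *past* of the particle consists of $U$ and $\beta|_{(-\infty,0]}$. It determines $P$ and is independent of $F$. The process $S$ is stationary and Gaussian by scaling. Differentiating the kernel shows that it has mean-square derivatives of all orders, and hence smooth paths.

Comparison with the Fejér kernel gives

$$\sum_{|t|\le N}r(t)^2\le C\iint\min\big(N,\;N^{-1}|\theta-\theta'|^{-2}\big)\,\nu(d\theta)\nu(d\theta').\tag{4}$$

We write $\operatorname{Ent}$ for Shannon entropy. Comparison with a two-sided geometric law shows that an integer-valued random variable $N$ satisfies

$$\operatorname{Ent}(N)\le C\sqrt{\mathbb E|N|}.\tag{5}$$

We use the following known results.

* **Ornstein [15].** A factor of a Bernoulli system is Bernoulli. A system generated by an increasing sequence of Bernoulli factors is Bernoulli.
* **Rokhlin–Sinai [18].** A factor of a Kolmogorov system is Kolmogorov.
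* **Shields [20].** Let $Z$ be a finite-valued ergodic stationary process, and let $Z^{(n)}$ be a concatenation of independent copies of $(Z_0,\dots,Z_{n-1})$. If $\bar d(Z,Z^{(n)})\to0$, then $Z$ is a factor of an i.i.d. sequence. Here $\bar d$ is the limit, over long initial segments, of the least expected fraction of disagreements in a coupling.
* **Poltoratski [17].** Let $\nu$ be singular, let $h\in L^1(\nu)$, and put $K_h(z)=\int h(\theta)(1-ze^{i\theta})^{-1}\nu(d\theta)$ for $|z|<1$. For $\nu$-a.e. $\theta$, the ratio $K_h/K_1$ has nontangential limit $h(\theta)$ at $e^{-i\theta}$.

### 2.3. Proof of the easy part of Theorem 1.1

The following argument is standard for Poisson suspensions; compare [6].

**Lemma 2.1.** *Suppose that $v(t)=\operatorname{Var}(W(t)\mid W(s),s\le0)\to\infty$ as $t\to\infty$. Let $\mathcal F_t$ be generated by the point process $\{(X_i|_{(-\infty,t]},Y_i)\}$. Then $\bigcap_t\mathcal F_t$ is trivial, so $\Pi$ is Kolmogorov.*

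*Proof.* Consider $\Phi=\prod_i(1-g(X_i,Y_i))$, where $0\le g\le 1_{\{|x(0)|\le b\}}$ for some $b$. These variables span a dense subspace of $L^2$.

Let $g_t$ be the conditional expectation of $g$, under the intensity measure, given the mark and the path up to time $-t$. The conditional law of $x(0)$ is Gaussian with variance $v(t)$, so $\|g_t\|_\infty\le Cv(t)^{-1/2}$. By the marking theorem,

$$\mathbb E(\Phi\mid\mathcal F_{-t})=\prod_i(1-g_t(X_i,Y_i)).$$

The second moment of this product is $\exp(-2\int g+\int g_t^2)$. Since $\int g_t^2\le\|g_t\|_\infty\int g\to0$, it converges to $(\mathbb E\Phi)^2$. ∎

In the fractional case $v(t)\ge\operatorname{Var}F(t)\to\infty$. This proves part 1 of Theorem 1.1.

### 2.4. Proof of Theorem 1.1: Finite potential

**Proposition 2.1.** *The system $GS(dx,W_H)$ is Bernoulli.*

*Proof.* Let $Z_0$ be a finite-valued function of the collection $\{X_i|_{[0,1]}:|X_i(0)|\le b\}$, and let $Z_t$ be its shifts. An increasing sequence of such processes generates the system. Indeed, distinct particles have distinct positions at integer times, so the pieces of paths can be glued together. It therefore suffices to verify Shields' condition for $Z$.

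We claim that, for large $M$, the block $(Z_t)_{0\le t<M}$ can be coupled with a copy that is independent of $(Z_t)_{t<0}$, with expected fraction of disagreements at most $C(\log M)^{-2}$. Applying this with $M=2^kn$, $k\ge0$, and using the triangle inequality, we get

$$\bar d(Z,Z^{(n)})\le C\sum_{k\ge0}(\log(2^kn))^{-2}\longrightarrow0 .$$

To prove the claim, put $\vartheta=(\log M)^{-4}$. Define the *profile* of a particle by

$$p(v)=M^{-H}P(Me^v)=M^{-H}U+e^{Hv}S(v+\log M),\qquad \log\vartheta\le v\le0.$$

Call the particle *regular* if $\|p\|_{C^{60}}\le1/\vartheta$. The expected number of regular particles is at most $2M^H/\vartheta$.

The $C^{60}$-norm of the second summand of $p$ has bounded expectation. A visit at time $t\in[0,M)$ confines $U$ to within distance $b$ of $-W_H(t)$. By Markov's inequality, irregular particles therefore make at most $C\vartheta M$ visits during $[0,M)$ in expectation.

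The unit ball of $C^{60}[0,1]$ has $\epsilon$-entropy $O(\epsilon^{-1/58})$ in $C^2$ [12]. Hence the regular profiles can be divided into

$$\exp\big(C\log(1/\vartheta)\,\vartheta^{-7/58}\big)=M^{o(1)}$$

cells of $C^2$-diameter at most $\vartheta^6$.

Suppose that $P$ and $\tilde P$ have profiles in the same cell. Then $g(s)=M^{-H}(P-\tilde P)(Ms)$ has $C^2[\vartheta,1]$-norm at most $C\vartheta^4$. By cubic interpolation, it extends to $[0,1]$ with $g(0)=g'(0)=0$ and $\|g''\|_\infty\le C\vartheta^2$. In terms of fractional integrals, $g=\mathcal I^{H+1/2}(\mathcal I^{3/2-H}g'')$. Thus $g$ has Cameron–Martin norm at most $C\vartheta^2$ for $F|_{[0,1]}$. By scaling, $P+F$ and $\tilde P+\tilde F$ can be coupled to agree on $[\vartheta M,M]$ with probability at least $1-C\vartheta^2$.

Now take an independent copy of the collection of all pasts. In each cell, pair as many particles of the two collections as possible. The cell counts are Poisson, so by Cauchy–Schwarz the expected number of unpaired regular particles is at most $M^{H/2+o(1)}$. Couple the futures within each pair as above, independently for different pairs, and give independent futures to all other particles. Both systems have the correct law, and the second is independent of the pasts of the first.

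The expected number of regular particles that are unpaired, or whose coupling fails, is at most $C\vartheta M^H$. By Cauchy–Schwarz and (2), their expected number of visits during $[0,M)$ is at most

$$C\big(\vartheta M^H\cdot M^{2-H}\big)^{1/2}=C\sqrt\vartheta\,M.$$

The two observations can disagree only at these visits, at visits of irregular particles, and before time $\vartheta M$. This proves the claim. ∎

**Proposition 2.2.** *In the fractional case, if $I_H<\infty$ $\nu$-a.e., then $\Pi$ is Bernoulli.*

*Proof.* For the window $[-b,b]$, consider the factor that records the paths $X_i$ and the values $Y_i(t)$, $t\in\tau(X_i)$. These factors increase to $\Pi$ as $b\to\infty$, since $Y$ is determined by its values at the integers. We realize each of them as a factor of the product of $\{X_i\}$ with an i.i.d. sequence. Proposition 2.1 and Ornstein's theorems then finish the proof.

Splitting $\nu$ over the sets $\{j\le I_H<j+1\}$ writes $Y$ as a sum of independent processes, which can be generated separately. So assume that $\int I_H\,d\nu<\infty$. Summing (4) over dyadic scales and using (2), we obtain

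$$\sum_tu(t)r(t)^2\le C\int I_H\,d\nu<\infty.$$

Hence, for $\mu$-a.e. $x$ and every $s\in\tau(x)$, we have $\sum_{t\in\tau(x)}r(t-s)^2<\infty$.

Define $J$ on the finitely supported vectors of $\ell^2(\tau(x))$ by $J\delta_t=Y(t)$, with values in the closed span of these variables. The adjoint is defined on every $Y(s)$, $s\in\tau(x)$, so $J$ is closable. The operator $Q_x=(J^*\bar J)^{1/2}$ satisfies

$$\langle Q_x\delta_s,Q_x\delta_t\rangle=r(s-t).$$

Its construction commutes with time shifts. It is measurable in $x$, because the projection onto the closed graph of $J$ is obtained by Gram–Schmidt orthogonalization.

Take an i.i.d. array of standard Gaussian variables indexed by $\mathbb Z\times\mathbb N$. At each time $t$, distribute the variables of row $t$ among the finitely many visitors, in order of position. Let $G_{i,t}$ be the variable given to particle $i$. Conditionally on the paths, the variables

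$$\sum_{s\in\tau(X_i)}\langle Q_{X_i}\delta_t,\delta_s\rangle\,G_{i,s},\qquad t\in\tau(X_i),$$

have the same joint law as the observed marks. ∎

This proves part 2 of Theorem 1.1.

### 2.5. Two lemmas on tests

Let $Z$ be a countable-valued process. A *test* is a $[0,1]$-valued function of $(z_0,\dots,z_{n-1})$ that changes by at most $1/n$ when one coordinate is changed. For a discrete random variable $R$ defined jointly with $Z$, put

$$\operatorname{gap}_n(Z,R)=\sup\big[\mathbb Ef_R(Z)-\mathbb Ef_{R'}(Z)\big].$$

Here $R'$ is a copy of $R$ independent of $Z$, and the supremum is over all families of tests indexed by the values of $R$. Modifying $Z$ changes the gap by at most twice the expected fraction of modified coordinates.

The first lemma is a known entropy inequality; see [19].

**Lemma 2.2.** *If $s>0$ and $\log\mathbb Ee^{s(f(Z)-\mathbb Ef(Z))}\le\Lambda$ for every test $f$, then $\operatorname{gap}_n(Z,R)\le(\operatorname{Ent}(R)+\Lambda)/s$.*

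*Proof.* Put $g_a=f_a(Z)-\mathbb Ef_a(Z)$ and $\pi(a)=\mathbb P(R=a)$. By Jensen's inequality,

$$s\,\mathbb Eg_R-\operatorname{Ent}(R)\le\log\mathbb E\big[\pi(R)e^{sg_R}\big]\le\log\sum_a\pi(a)\,\mathbb Ee^{sg_a}\le\Lambda.\qquad∎$$

**Lemma 2.3.** *If $Z$ has the law of a factor of an i.i.d. sequence and $\operatorname{Ent}(R_n)=o(n)$, then $\operatorname{gap}_n(Z,R_n)\to0$.*

*Proof.* Realize the i.i.d. sequence on an extension of the probability space. Given $\epsilon>0$, choose a finite-range coding $Z'$ with $\mathbb P(Z_0\neq Z_0')<\epsilon$. By the bounded differences inequality, Lemma 2.2 applies to $Z'$ with $\Lambda=C_\epsilon s^2/n$. Taking $s=(n(1+\operatorname{Ent}(R_n)))^{1/2}$ gives $\limsup\operatorname{gap}_n(Z,R_n)\le2\epsilon$. ∎

### 2.6. Marks cannot be imitated

In this subsection $\mu$ and $A$ are general, $\nu$ has no atoms, and $r(0)=1$. For a finite set $D\subset\mathbb Z$ put

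$$\Gamma(D)=\sup_{s\in\mathbb Z}\sum_{t\in D}r(t-s)^2.$$

We assume that, for some $C_0,c>0$,

$$\int\Gamma(\tau_n)\,d\mu\le C_0n^{1-c}\qquad\text{for all }n.\tag{6}$$

This implies $L(n)\le C_0n^{1-c}$. To check (6), note that $\Gamma(D)$ is at most the operator norm, and hence the Hilbert–Schmidt norm, of the matrix $(r(s-t))_{s,t\in D}$. By Cauchy–Schwarz,

$$\Big(\int\Gamma(\tau_n)\,d\mu\Big)^2\le nL(n)\sum_{|t|<n}u(t)r(t)^2.\tag{7}$$

Fix an integer $\gamma\ge\max(2,10/c)$, and put $q=2\gamma+1$ and $m=2\gamma+2$. To a mark $Y$ we associate the vectors

$$y(t)=\big(Y(t+j)-Y(t)\big)_{1\le j\le m}\in\mathbb R^m.$$

We use the maximum norm on $\mathbb R^m$. Since $\nu$ has infinite support, $y(t)$ has a bounded density.

A *$\delta$-description of $[0,n)$* is a discrete random variable that lists one pair $(D_i,\hat Y_i)$ for each particle with $\tau_n(X_i)\neq\emptyset$. The finite set $D_i\subset\mathbb Z$ must contain $t,\dots,t+m$ for every $t\in\tau_n(X_i)$. The function $\hat Y_i:D_i\to\mathbb R$ must satisfy $|\hat Y_i-Y_i|\le\delta/2$ on $D_i$.

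**Proposition 2.3.** *Assume (6), and let $p>0$. There are $\delta\in(0,1)$ and an infinite set $\mathcal N\subset\mathbb N$, depending only on $\nu,C_0,c,p$, with the following property. Let $Z$ be jointly stationary with $\Pi$ and take countably many values in $\mathbb R^m$. Suppose that*

$$\mathbb P\big(\exists i:\ 0\in\tau(X_i),\ |y_i(0)-Z_0|\le\delta\big)\ge p.\tag{8}$$

*Then $\operatorname{gap}_n(Z,R)\ge p/2$ for every $n\in\mathcal N$ and every $\delta$-description $R$ of $[0,n)$.*

*Proof.* Let $n_0\ge m$ be a large integer. Put $n_{k+1}=n_k^\gamma$, $\mathcal N=\{n_k:k\ge1\}$ and $\delta=1/(3n_0)$. A *$k$-block* is an integer interval $I=[jn_k,(j+1)n_k)$, and we write $I^+=[jn_k,(j+2)n_k)$. Two $k$-blocks $I,J$ are *linked* if $|r(s-t)|>n_k^{-4}$ for some $s\in I^+$ and $t\in J^+$. Every block is linked to itself.

Fix a deterministic sequence $z$ in $\mathbb R^m$. A $0$-block is *$\epsilon$-bad* if it contains a time $t$ with $|y(t)-z_t|\le\epsilon$. A $(k+1)$-block is *$\epsilon$-bad* if it contains $q$ pairwise unlinked $\epsilon$-bad $k$-blocks.

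**Claim 2.1.** *If $n_0$ is large, then for every $z$, each $k$-block is $3\delta$-bad with probability at most $n_k^{-2\gamma}$.*

Put $\epsilon_k=1/n_0+\sum_{j\ge k}2/n_j$, so that $3\delta\le\epsilon_k\le5/n_0$. Let $p_k$ be the supremum, over $z$ and over $k$-blocks, of the probability of being $\epsilon_k$-bad. The density bound gives $p_0\le Cn_0^{1-m}\le n_0^{-2\gamma}$.

Take pairwise unlinked $k$-blocks $I_1,\dots,I_q$. Let $\Sigma$ be the covariance matrix of $Y$ on $\bigcup_jI_j^+$, and let $\Sigma_0$ be its block diagonal part. Then $\|\Sigma-\Sigma_0\|\le v:=2qn_k^{-3}$. The identity

$$\Sigma+v\,\mathrm{Id}=\Sigma_0+(\Sigma-\Sigma_0+v\,\mathrm{Id})$$

gives a coupling $Y+G=\tilde Y+\tilde G$. Here $\tilde Y$ has covariance $\Sigma_0$, and all coordinates of $G$ and $\tilde G$ are centered Gaussian with variance $v$. Hence $\max|Y-\tilde Y|\le1/n_k$, except on an event of probability at most $8qn_ke^{-n_k/(16q)}$.

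Outside this event, a block that is $\epsilon_{k+1}$-bad for $Y$ is $\epsilon_k$-bad for $\tilde Y$. The $q$ blocks of $\tilde Y$ are independent. A union bound over the choice of blocks gives

$$p_{k+1}\le n_{k+1}^q\big(p_k^q+8qn_ke^{-n_k/(16q)}\big).$$

If $p_k\le n_k^{-2\gamma}=n_{k+1}^{-2}$, the first term is at most $n_{k+1}^{-2\gamma-1}$. So is the second, for all $k$, when $n_0$ is large. The claim follows by induction.

Now let $n=n_K$. For $B\subset[0,n)\cap\mathbb Z$ define

$$\operatorname{cost}(B)=5q\sum_{k<K}n_k^9\sum_{(k+1)\text{-blocks }I}\Gamma(B\cap I).$$

By (6) and $\gamma c\ge10$,

$$\mathbb E\sum_i\operatorname{cost}(\tau_n(X_i))\le5qC_0n\sum_kn_k^{9-\gamma c}\le\frac{10qC_0}{n_0}\,n.\tag{9}$$

**Claim 2.2.** *If $[0,n)$ is not $3\delta$-bad, then every $B$ contains at most $\operatorname{cost}(B)$ times $t$ with $|y(t)-z_t|\le3\delta$.*

Each such time lies in a bad $0$-block. So, for some $k<K$, it lies in a bad $k$-block whose $(k+1)$-block $I$ is not bad. In $I$, choose a maximal family of pairwise unlinked bad $k$-blocks. It has fewer than $q$ members, and every bad $k$-block in $I$ is linked to one of them.

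If the $k$-block of $t$ is linked to $J$, then $r(t-s)^2>n_k^{-8}$ for some $s$ in a set of at most $5n_k$ integers that depends only on $J$. At most $5n_k^9\Gamma(B\cap I)$ points of $B\cap I$ have this property. Summing over $J$, $I$ and $k$ proves the claim.

We can now define the tests. For a value $a=((D_i,\hat Y_i))_i$ of the description, form $\hat y_i$ from $\hat Y_i$ as $y$ was formed from $Y$. Put

$$f_a(z)=\frac1n\max_{(B_i)}\Big[\#\{t:\exists i,\ t\in B_i,\ |\hat y_i(t)-z_t|\le2\delta\}-\sum_i\operatorname{cost}(B_i)\Big].$$

Here $B_i$ runs over the sets of times in $[0,n)$ at which $\hat y_i$ is defined. Each $f_a$ is a test.

We have $|\hat y_i-y_i|\le\delta$. Choosing $B_i=\tau_n(X_i)$ and using (8) and (9), we obtain

$$\mathbb Ef_R(Z)\ge p-10qC_0/n_0.$$

Let $(\Pi',R')$ be an independent copy of $(\Pi,R)$. By Claim 2.2, $f_{R'}(Z)=0$ unless $[0,n)$ is $3\delta$-bad, with $z=Z$, for the mark of some listed particle of $\Pi'$. By Claim 2.1, this has probability at most $L(n)n^{-2\gamma}\le C_0/n_0$. The gap is therefore at least $p-(10q+1)C_0/n_0$, which exceeds $p/2$ for large $n_0$. ∎

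### 2.7. Marks with infinite potential are predictable

In this subsection we are in the fractional case, $r(0)=1$, and $I_H=\infty$ $\nu$-a.e. The function $I_H$ is locally Lebesgue integrable, so $\nu$ is singular. The assumption is equivalent to

$$\sum_{k\ge0}2^{k(1-H)}\nu(B(\theta,2^{-k}))=\infty\qquad\text{for $\nu$-a.e. }\theta.\tag{10}$$

Fix $\ell\in\mathbb N$. Let $D(x)$ be the union of the integer intervals $[j\ell,(j+2)\ell)$ over all $j$ for which $[j\ell,(j+1)\ell)$ contains a visit of $x$. For $s\in D(x)$ define

$$\epsilon_N(s,x)^2=\min_{(a_t)}\Big[\mathbb E\Big(Y(s)-\sum_ta_tY(t)\Big)^2+\sum_ta_t^2\Big],$$

where $t$ runs over $D(x)\cap[s-N,s)$. Clearly $\epsilon_N\le1$.

**Lemma 2.4.** *For $\mu$-a.e. $x$ and every $s\in D(x)$, we have $\epsilon_N(s,x)\to0$ as $N\to\infty$.*

*Proof.* Let $G_t$ be i.i.d. standard Gaussian variables independent of $Y$. We work in the Hilbert space spanned by $Y$ and $G$, with $x$ as a parameter. Let $\Theta_s$ be the projection onto the closed span of $\{Y(t)+G_t:t\in D(x),\,t<s\}$. We must show that $\Theta_sY(s)=Y(s)$.

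Let $e_s$ be the unit vector proportional to $Y(s)-\Theta_sY(s)+G_s$. The vectors $e_s$, $s\in D(x)$, are orthonormal. The inner product $\langle Y(s),e_s\rangle$ is a positive multiple of $\|Y(s)-\Theta_sY(s)\|^2$, so it suffices to prove that it vanishes.

Invariance of $\mu$ under shifts by $\ell$, followed by Bessel's inequality, gives

$$\int\sum_{s\in D\cap[-\ell,0)}\sum_{t\in D}\langle Y(t),e_s\rangle^2d\mu=\int\sum_{t\in D\cap[-\ell,0)}\sum_{s\in D}\langle Y(t),e_s\rangle^2d\mu<\infty.\tag{11}$$

By the same invariance we may take $s\in[-\ell,0)$. Then the event $\{s\in D\}$ and the vector $e_s$ are determined by the past. Write

$$b_t=\langle Y(t),e_s\rangle=\int e^{it\theta}h(\theta)\nu(d\theta),\qquad h\in L^2(\nu).$$

We show that $h=0$.

By (3), the conditional probability of a visit at time $t\ge1$, given the past, is at least $c(U)\,t^{-H}\exp(-C_1S(\log t)^2)$, where $c(U)>0$. Since $\tau\subset D$, (11) implies that, for almost every past with $s\in D$,

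$$\sum_{t\ge1}t^{-H}e^{-C_1S(\log t)^2}b_t^2<\infty.\tag{12}$$

Define

$$\kappa_k=\inf_{v\in\mathbb R}\exp\big(-C_1S(v)^2+\tfrac H2|v-k\log2|\big),\qquad\rho_k=e^{-2^{-k}}.$$

The $\kappa_k$ are identically distributed. They lie in $(0,1]$, because $S(v)^2=o(|v|)$ almost surely. With $w_k=t/2^k$, we have

$$\sum_k\kappa_k2^{-kH}\rho_k^{2t}\le t^{-H}e^{-C_1S(\log t)^2}\sum_kw_k^H\max(w_k,w_k^{-1})^{H/2}e^{-2w_k}.$$

The last sum is bounded uniformly in $t$. Since $K_h(z)=\sum_{t\ge0}b_tz^t$, Parseval's identity and (12) yield

$$\sum_k\kappa_k2^{-kH}\int_{-\pi}^\pi|K_h(\rho_ke^{-i\varphi})|^2d\varphi<\infty.\tag{13}$$

Suppose that $h\ne0$. Comparison with the Poisson kernel gives

$$\operatorname{Re}K_1(\rho_ke^{-i\varphi})\ge c_12^k\nu(B(\varphi,2^{1-k})).$$

By Poltoratski's theorem, there are $c_2>0$, $k_0$ and a set $E$ with $\nu(E)>0$ such that

$$|K_h(\rho_ke^{-i\varphi})|\ge c_22^k\nu(B(\varphi,2^{1-k}))$$

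whenever $k\ge k_0$ and $B(\varphi,2^{-k})$ meets $E$. For $k\ge k_0$ it follows that

$$\begin{aligned}\int|K_h(\rho_ke^{-i\varphi})|^2d\varphi&\ge c_2^24^k\int\!\!\int_{E\cap B(\varphi,2^{-k})}\nu(B(\theta,2^{-k}))\,\nu(d\theta)\,d\varphi\\&=2c_2^2\,2^k\int_E\nu(B(\theta,2^{-k}))\,\nu(d\theta).\end{aligned}$$

Together with (13), this shows that

$$\sum_k\kappa_k2^{k(1-H)}\nu(B(\theta,2^{-k}))<\infty\tag{14}$$

on a set of positive $\nu$-measure.

On the other hand, if $d_k\ge0$ are deterministic and $\sum d_k=\infty$, then $\sum\kappa_kd_k=\infty$ almost surely. Indeed, $\inf_k\mathbb E[\kappa_k1_\Omega]>0$ for every event $\Omega$ of positive probability, so the sum cannot be bounded on such an event. By (10) and Fubini's theorem, almost surely the series (14) diverges for $\nu$-a.e. $\theta$. Hence $h=0$ for almost every past with $s\in D$. ∎

**Proposition 2.4.** *For every $m$ and every $\delta\in(0,1)$, there are $\delta$-descriptions $R_n$ of $[0,n)$ with $\operatorname{Ent}(R_n)=o(n)$.*

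*Proof.* Fix $\ell\ge m$ and $N$, and let $n\ge\ell$. List the particles with $\tau_n\ne\emptyset$ in order of their starting points. Define $D_i$ like $D(X_i)$, but using only the visits in $[0,n)$.

We first encode the domains. Let $J$ be minimal with $2^J\ell\ge n$. For each particle, the intervals $[j2^k\ell,(j+1)2^k\ell)$, $0\le k\le J$, that meet $\tau_n$ form a subtree of a binary tree. This subtree determines $D_i$ and has a prefix-free code with two bits per vertex. The list of domains therefore has entropy at most

$$C+C\sum_{k\le J}2^{J-k}L(2^k\ell)\le C+Cn\ell^{H-1}.\tag{15}$$

To encode the values we use dithered rounding. Let $d_t$ be i.i.d. uniform on $[0,\delta)$ and independent of $\Pi$. Let $\hat Y_i(t)$ be the point of $d_t+\delta\mathbb Z$ nearest to $Y_i(t)$. For a fixed particle, the rounding errors are independent, uniform on $[-\delta/2,\delta/2]$, and independent of $\Pi$.

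Condition on the domains, and let $s\in D_i\cap[N+\ell,n-\ell)$. Predict $Y_i(s)$ by $\sum_ta_t\hat Y_i(t)$, with the coefficients that define $\epsilon_N(s,X_i)$. These coefficients depend only on $D_i$, and the mean square error is at most $\epsilon_N(s,X_i)^2$. Round the prediction to $d_s+\delta\mathbb Z$. The result differs from $\hat Y_i(s)$ by $\delta$ times an integer. Since $d_s$ is independent of both $Y_i(s)$ and the prediction, this integer has mean absolute value at most $\epsilon_N(s,X_i)/\delta$.

For the remaining pairs $(i,s)$ use the prediction $0$. Their expected number is bounded in $n$.

Given the $d_t$, the domains and these integers determine the description. By (5) and (15), its conditional entropy given the $d_t$, divided by $n$, has upper limit at most

$$C\ell^{H-1}+\frac{C}{\ell\sqrt\delta}\int\sum_{s\in D(x)\cap[0,\ell)}\sqrt{\epsilon_N(s,x)}\,\mu(dx).$$

For each $n$, fix values of the $d_t$ for which the entropy is at most its average. Now let $N\to\infty$, using Lemma 2.4 and dominated convergence, and then let $\ell\to\infty$. ∎

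### 2.8. Proof of Theorem 1.1: Infinite potential

Under the assumptions of part 3, there is a symmetric set $E\subset\{I_H=\infty\}$ of positive $\nu$-measure, bounded away from $0$, such that $\nu'=\nu|_E$ satisfies

$$\nu'(B(\theta,\rho))\le C\rho^a\qquad\text{for all }\theta,\rho\tag{16}$$

with some $a\in(0,1-H)$. By the density theorem for Radon measures, $\nu'$ satisfies (10).

Write $Y=Y'+Y''$ with independent summands, where $Y'$ has spectral measure $\nu'$. The set $E$ is Lebesgue null, and the increments of $W_H$ have absolutely continuous spectrum. Thus $Y'$ is obtained from the increments of $W_H+Y$ by a linear filter supported on $E$. In particular, $Y_i'$ is a measurable function of the path $V_i$, and this function commutes with time shifts.

We apply Sections 2.6 and 2.7 to the marks $Y'$, normalized to have variance $1$. By (2), (4) and (16),

$$\sum_{|t|<n}u(t)r(t)^2\le Cn^{1-H-a}.$$

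So (7) gives (6) with $c=a/2$.

Let $i(t)$ be the particle for which $|V_i(t)|$ is smallest, and put $p=\mathbb P(|X_{i(0)}(0)|\le1)>0$. Take $\delta$ from Proposition 2.3, and let $Z_t$ be $y_{i(t)}(t)$ rounded to $\delta\mathbb Z^m$. Then $Z$ is a factor of $\mathfrak P$ and satisfies (8).

Propositions 2.3 and 2.4 give descriptions with $\operatorname{Ent}(R_n)=o(n)$ and $\operatorname{gap}_n(Z,R_n)\ge p/2$ for infinitely many $n$. By Lemma 2.3, $\mathfrak P$ is not Bernoulli. This completes the proof of Theorem 1.1. ∎

## 3. Nonisomorphic systems and Brown–Resnick processes

A *Cantor spectrum of dimension $\alpha$* will mean a symmetrized affine copy of the Cantor measure of dimension $\alpha$ from Section 1.2, supported in $[-1,1]\setminus\{0\}$. It satisfies (16) for $a\le\alpha$, and its support is covered by $C\rho^{-\alpha}$ intervals of length $\rho\le1$.

**Lemma 3.1.** *If $Y$ has a Cantor spectrum of dimension $\alpha\le1/10$, then for all $m$ and $\delta$ there are $\delta$-descriptions with $\operatorname{Ent}(R_n)\le C(1+L(n))\,n^{5\alpha}\log n$, $n\ge2$.*

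*Proof.* Take $D_i=[0,n+m)\cap\mathbb Z$, and write $Y(t)=\int e^{it\theta}\zeta(d\theta)$. Cover the spectrum by at most $Cn^{5\alpha}$ disjoint intervals $J_l$ of length $n^{-5}$, and choose $\theta_l\in J_l$. Let $\zeta_l$ be $\zeta(J_l)$ rounded to $n^{-5}(\mathbb Z+i\mathbb Z)$. Each $\zeta_l$ has entropy $O(\log n)$.

For $t\in D_i$, the approximation $\operatorname{Re}\sum_le^{it\theta_l}\zeta_l$ to $Y(t)$ has mean absolute error $O(n^{-4})$. Correct it by the multiple of $\delta$ nearest to the error. By (5), these corrections have total entropy $O(1)$. Finally, the number of listed particles is Poisson with mean $L(n)$. ∎

**Proof of Theorem 1.2.** For a probability preserving system, let $\chi$ be the infimum of the numbers $a$ with the following property: there are a countable-valued factor process $Z$, a number $\epsilon>0$ and, for infinitely many $n$, random variables $R_n$ such that

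$$\operatorname{Ent}(R_n)\le n^a\qquad\text{and}\qquad\operatorname{gap}_n(Z,R_n)\ge\epsilon.$$

Then $\chi$ is an isomorphism invariant, and it can only increase on passing to a factor. An invariant in a similar spirit was used by Austin [1] for random walks in random scenery.

Let $\nu=\sum_{j\ge10}2^{-j}\nu_j$, where the $\nu_j$ are Cantor spectra of dimension $1/j$ with disjoint supports. We show that $GS(dx,W_H+Y)$ has $\chi=H$.

For the upper bound, repeat Section 2.8 with $E=\operatorname{supp}\nu_j$, using Lemma 3.1 in place of Proposition 2.4. This gives $\chi\le H+5/j$ for all $j$.

For the lower bound, let $Z$ be a countable-valued factor of $\Pi$, and suppose that $\operatorname{Ent}(R_n)\le n^{H-2\epsilon}$. We show that the gap tends to $0$. By approximation, we may assume that $Z_t$ depends only on the marked particles with $|X_i(t)|\le b$. Use the window $[-b,b]$.

Let $Z'$ be computed like $Z$ after deleting the particles with $|\tau_n|>n^{1-H+\epsilon}$. By (2), this changes an expected fraction $O(n^{-\epsilon})$ of the coordinates. For a test $f$, adding one retained particle changes $f(Z')$ by at most $g=|\tau_n|/n\le n^{\epsilon-H}$. Put $g=0$ for deleted particles. The bounded differences inequality for Poisson processes gives

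$$\log\mathbb Ee^{s(f(Z')-\mathbb Ef(Z'))}\le\int(e^{sg}-1-sg)\,d\mu.$$

To obtain this inequality, split the Poisson process into $k$ independent processes of equal intensity, apply $\log\mathbb Ee^{w-\mathbb Ew}\le\mathbb E(e^{|w|}-1-|w|)$ to each step of the Doob martingale, and let $k\to\infty$.

For $s=n^{H-\epsilon}$ we have $sg\le1$, so by (2) the integral is at most $Cs^2n^{-H}$. Lemma 2.2 gives $\operatorname{gap}_n(Z',R_n)=O(n^{-\epsilon})$. Hence $\chi\ge H$. ∎

**Proof of Theorem 1.3.** Let $Y$ have a Cantor spectrum of dimension $1/10$. Let $O_j$ be independent stationary Ornstein–Uhlenbeck processes with covariances $e^{-|t|/2^j}$. For small $\epsilon>0$ put

$$W(t)=\epsilon\sum_{j\ge1}(O_j(t)-O_j(0)),\qquad\sigma^2(t)=\operatorname{Var}W(t)\le C\epsilon^2\log(2+|t|).$$

Let $\{X_i\}=GS(e^{-x}dx,W-\sigma^2/2)$, and let

$$\eta(t)=\max_i\big(X_i(t)+Y_i(t)-\tfrac12\big).$$

This is the Brown–Resnick process of $W+Y$. We have $v(t)\ge\epsilon^2\sum_j(1-e^{-2t/2^j})\to\infty$. By Lemma 2.1, $\eta$ is Kolmogorov and has trivial tail.

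Take the window $A=[0,\infty)$. Then $u(t)\le1$ and, uniformly for small $\epsilon$,

$$L(n)\le\mathbb E\max_{t=0,\dots,n-1}e^{W(t)}\le\Big(\sum_{t=0}^{n-1}\mathbb Ee^{40W(t)}\Big)^{1/40}\le Cn^{1/20}.$$

By (4), $\sum_{|t|<n}r(t)^2\le Cn^{9/10}$. So (7) gives (6) with $c=1/40$ and with $C_0$ independent of $\epsilon$. This fixes $m$. Put

$$b=\log(2m+2),\qquad p=\tfrac14e^{-b-3}\,\mathbb P\Big(\min_{0\le j\le m}Y(j)\ge-1\Big).$$

Take $\delta$ from Proposition 2.3. It does not depend on $\epsilon$. Now choose $\epsilon$ so small that $\max_{0\le j\le m}|W(j)-\sigma^2(j)/2|\le\delta/2$ with probability at least $1/2$.

Consider the event that some particle $i$ has $U_i\ge b+3$ and that, at each time $j=0,\dots,m$,

* $Y_i(j)\ge-1$ and $|X_i(j)-U_i|\le\delta/2$;
* every other term in the maximum defining $\eta(j)$ is at most $b$.

Such a particle attains the maximum at these times, so it is unique. Since $\mathbb P(\eta(j)>b)\le e^{-b}$, the Mecke formula shows that the event has probability at least $p$.

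Let $Z_t$ be $(\eta(t+j)-\eta(t))_{1\le j\le m}$ rounded to $\delta\mathbb Z^m$. On the above event, $|Z_0-y_i(0)|\le\delta$, so (8) holds. Lemma 3.1 provides descriptions of entropy $O(n^{11/20}\log n)=o(n)$. By Proposition 2.3 and Lemma 2.3, $Z$ is not a factor of an i.i.d. sequence. Since $Z$ is a factor of $(\eta(t))_{t\in\mathbb Z}$, the theorem follows. ∎

## 4. Open questions

Theorem 1.1 does not cover spectral measures of dimension zero. We expect a second transition there, because a mark of very low complexity can be imitated by other particles.

All our non-Bernoulli examples have a singular spectral component. Is $GS(dx,W)$ Bernoulli whenever the variance of $W$ is unbounded and its increments have absolutely continuous spectrum?

Finally, we do not know whether the systems of Corollary 1.1 with different values of $\rho\le1/4$ are isomorphic.

## References

1. T. Austin, Scenery entropy as an invariant of RWRS processes, preprint (2014).
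2. C. Dombry and Z. Kabluchko, Ergodic decompositions of stationary max-stable processes in terms of their spectral functions, arXiv:1601.00792.
3. S. Engelke and Z. Kabluchko, Max-stable processes and stationary systems of Lévy particles, arXiv:1412.7444.
4. G. Grabinsky, Poisson process over σ-finite Markov chains, *Pacific J. Math.* 111 (1984).
5. F. den Hollander and J. Steif, Mixing properties of the generalized $T,T^{-1}$-process, *J. Anal. Math.* 72 (1997).
6. É. Janvresse, T. Meyerovitch, E. Roy and T. de la Rue, Poisson suspensions and entropy for infinite transformations, *Trans. Amer. Math. Soc.* 362 (2010).
7. Z. Kabluchko, Stationary systems of Gaussian processes, *Ann. Appl. Probab.* 20 (2010), 2295–2317.
8. Z. Kabluchko and M. Schlather, Ergodic properties of max-infinitely divisible processes, arXiv:0905.4196.
9. Z. Kabluchko, M. Schlather and L. de Haan, Stationary max-stable fields associated to negative definite functions, *Ann. Probab.* 37 (2009).
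10. S. Kalikow, A Poisson random walk is Bernoulli, *Comm. Math. Phys.* 81 (1981).
11. S. Kalikow, $T,T^{-1}$ transformation is not loosely Bernoulli, *Ann. of Math.* 115 (1982).
12. A. N. Kolmogorov and V. M. Tikhomirov, ε-entropy and ε-capacity of sets in function spaces, *Uspekhi Mat. Nauk* 14 (1959).
13. K. Marton and P. Shields, The positive-divergence and blowing-up properties, *Israel J. Math.* 86 (1994).
14. I. Molchanov and K. Stucki, Stationarity of multivariate particle systems, arXiv:1201.4765.
15. D. Ornstein, *Ergodic Theory, Randomness, and Dynamical Systems*, Yale Univ. Press, 1974.
16. D. Ornstein and P. Shields, An uncountable family of K-automorphisms, *Adv. Math.* 10 (1973).
17. A. Poltoratski, Boundary behavior of pseudocontinuable functions, *St. Petersburg Math. J.* 5 (1994).
18. V. A. Rokhlin and Ya. G. Sinai, Construction and properties of invariant measurable partitions, *Dokl. Akad. Nauk SSSR* 141 (1961).
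19. D. Russo and J. Zou, Controlling bias in adaptive data analysis using information theory, *Proc. AISTATS* (2016).
20. P. Shields, Almost block independence, *Z. Wahrsch. Verw. Gebiete* 49 (1979).
21. A.-S. Sznitman, Vacant set of random interlacements and percolation, *Ann. of Math.* 171 (2010).
22. K. L. Volkovysskii and Ya. G. Sinai, Ergodic properties of an ideal gas with an infinite number of degrees of freedom, *Funct. Anal. Appl.* 5 (1971).
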